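\documentclass[10pt,a4paper]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{times,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Conical singularities of general higher order elliptic operators and of anisotropic elasticity come arbitrarily close to the energy bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Dirichlet problem near the vertex of a cone for elliptic operators of order $2m$ with real constant coefficients in dimensions $n>2m$. Solutions behave there like $|x|^\lambda$, and finite energy requires only $\re\lambda>m-\frac n2$. For cones lying above a graph, Kozlov and Maz'ya improved this bound by $\frac12$, which gives continuity when $n=2m+1$. We show that for general cones no improvement is possible. For all $m\ge2$ and $n>2m$, every point of the line $\re\lambda=m-\frac n2$ is a limit of exponents of explicit scalar operators in cones with smooth cross section. The same holds in three-dimensional anisotropic elasticity, where the displacement of a clamped homogeneous body may blow up almost like $|x|^{-1/2}$. It follows that Wiener's test is valid for all operators of order $2m\ge4$ only if $n=2m$. In particular it fails for $n=2m+1$, although every fundamental solution is positive in this dimension. The proofs use symbols which nearly vanish on a circular cone, as Grunau, Romani and Sweers did to obtain sign changing fundamental solutions.
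\end{abstract}

\section{Introduction and main results}

\paragraph{Elliptic operators with constant coefficients.}
We consider
\begin{equation}\label{L}
L=(-1)^mQ\Big(\frac{\partial}{\partial x}\Big)\qquad\text{in }\R^n,
\end{equation}
where the symbol $Q(\xi)$ is a real symmetric $\nu\times\nu$ matrix of homogeneous polynomials of degree $2m$, positive definite for $\xi\ne0$. Our main interest is in scalar operators, $\nu=1$, and in linear elasticity, where $m=1$ and $\nu=n=3$. Unless stated otherwise we assume that
$$h:=\frac n2-m>0 .$$
Then $L$ has a unique fundamental solution $F$ which is homogeneous of degree $2m-n$. In any bounded open set $\Omega$ the Dirichlet problem
\begin{equation}\label{D}
Lu=f\in C_0^\infty(\Omega),\qquad u\in H^m_0(\Omega),
\end{equation}
is uniquely solvable, and Sobolev's inequality gives $u\in L^{2n/(n-2m)}(\Omega)$.

\paragraph{Cones and their exponents.}
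Let $S$ be the unit sphere. To a closed set $E\subset S$ we associate the open cone
$$\mathcal C_E:=\{r\omega:\ r>0,\ \omega\in S\setminus E\}.$$
We call $\lambda\in\C$ an \emph{exponent} of $L$ in $\mathcal C_E$ if
$$L\big(r^\lambda\Phi(\omega)\big)=0\quad\text{in }\mathcal C_E\qquad\text{for some }\Phi\in H^m_0(S\setminus E)\setminus\{0\}.$$
By Kondrat'ev's theory \cite{Ko}, these homogeneous solutions govern the behaviour of solutions of \eqref{D} at a conical point. They have finite energy near the vertex precisely when $\re\lambda>-h$. The \emph{energy line} $\re\lambda=-h$ never contains an exponent.

\paragraph{Regularity questions.}
The smoothness of solutions at the vertex is decided by the distance of the exponents from the energy line. So one asks: \emph{is there a strip around this line, depending only on $m$ and $n$, which is free of exponents for all operators and all cones?} For the Laplacian the maximum principle excludes $2-n\le\lambda\le0$, but no such tool exists for $m\ge2$ or for systems.

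A related question concerns Wiener's test. The point $0\in\partial\Omega$ is called \emph{regular} if all solutions of \eqref{D} tend to $0$ at this point. One says that the test is valid for $L$ if regularity is always equivalent to
\begin{equation}\label{Wiener}
\int_0^1C_{2m}(B_t\setminus\Omega)\,t^{2m-n-1}\,dt=\infty,
\end{equation}
where $C_{2m}$ is the Bessel capacity. Condition \eqref{Wiener} holds at the vertex of $\mathcal C_E$ whenever $E$ has interior points. \emph{In which dimensions is the test valid for all operators of order $2m$?}

\paragraph{Previous results.}
Kozlov and Maz'ya \cite{KM}, see also \cite[Chapter 11]{KMR}, proved that the strip
\begin{equation}\label{strip}
|\re\lambda+h|\le\tfrac12
\end{equation}
is free of exponents for every operator \eqref{L}, provided that the cone lies above the graph of a function which is smooth away from the origin. The Rellich identities of Pipher and Verchota \cite{PV} for Lipschitz domains are of the same nature. In the lowest dimension $n=2m+1$ the strip \eqref{strip} reaches $\re\lambda=0$, so solutions are H\"older continuous at the vertex. This covers in particular three-dimensional elasticity; compare also \cite{DK}. For the \emph{isotropic} Lam\'e system the graph condition is not needed, see \cite[Chapter 3]{KMR}, and for a range of Lam\'e constants there are results in arbitrary domains \cite{LM}.

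In higher dimensions Maz'ya and Nazarov \cite{MN} found irregular vertices. They remove a thin cone around a direction in which $F<0$, and this moves the exponent $0$ slightly to the left. Symbols with such directions were given in \cite{MN,Da} for $n\ge2m+3$. Grunau, Romani and Sweers \cite{GRS} showed that they exist for $m\ge2$ exactly when $n\ge2m+2$, while $F$ is always positive if $n=2m+1$. The exponents produced by thin cones are close to $0$, so they are compatible with \eqref{strip}. Unbounded solutions are also known for complex constant coefficients \cite{MNP} and for measurable coefficients \cite{Da}; neither case is considered here.

Maz'ya \cite{Ma1} proved Wiener's test for all scalar operators if $n=2m$, and for $n>2m$ under an integral condition called positivity with the weight $F$. He asked whether pointwise positivity of $F$ is sufficient \cite[Problem 1]{Ma2}. Very recently Li \cite{Li} gave a negative answer for $(-\Delta)^m$, when $m=2$, $n\ge9$, or $m\ge3$, $n\ge2m+3$.

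None of these counterexamples applies to $n=2m+1$. There $F$ cannot change sign, the test is valid for $(-\Delta)^m$, and all graph cones are regular. By \cite{GRS}, Maz'ya's question in this dimension is the question whether the test holds for \emph{every} operator. To the best of our knowledge this has remained open, as has the validity of \eqref{strip} in general cones.

\paragraph{Aim and results.}
We answer both questions. Put $d:=n-2m+1\ge2$, so that $h=\frac{d-1}2$, and write
$$x=(x_0,x',y)\in\R\times\R^d\times\R^{2m-2}.$$
The dual variables are $\xi=(\xi_0,\xi')$ and $\eta$. For $m=1$ the variables $y$ and $\eta$ are absent. Our cones are obtained by removing from $S$ a small set close to
\begin{equation}\label{Sigma}
\Sigma=\Sigma_\beta:=\{\pm(\cos\beta,\,e\sin\beta,\,0):\ e\in\mathbb S^{d-1}\},\qquad 0<\beta<\tfrac\pi4 .
\end{equation}

\begin{thm}[Scalar operators]\label{T1}
Let $m\ge2$, $n>2m$, $\tau\in\R$ and $\delta>0$. There exist $\eps>0$, $\beta\in(0,\frac\pi4)$ and a closed tubular neighbourhood $E$ of $\Sigma_\beta$ such that the operator with the symbol
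\begin{equation}\label{Qeps}
Q_\eps(\xi,\eta)=\Big((\xi_0^2-|\xi'|^2)^2+\eps^2|\xi|^4+|\eta|^4\Big)\big(\eps^2|\xi|^2+|\eta|^2\big)^{m-2}
\end{equation}
has an exponent $\lambda$ in $\mathcal C_E$ with
\begin{equation}\label{close}
\re\lambda>-h,\qquad|\lambda-(-h+i\tau)|<\delta .
\end{equation}
The cross section $S\setminus E$ is smooth and connected.
\end{thm}

For the proof, see Section~\ref{S4}. In elasticity we use the transversely isotropic material with the stored energy
\begin{equation}\label{energy}
(1-\eps^2)(\operatorname{tr}\gamma)^2+4(\gamma_{01}^2+\gamma_{02}^2)+2\eps^2|\gamma|^2,\qquad\gamma=\tfrac12(\nabla u+\nabla u^T).
\end{equation}
For $0<\eps<1$ this form is positive definite on symmetric matrices.

\begin{thm}[Three-dimensional elasticity]\label{T2}
Let $n=3$, $m=1$, $\tau\in\R$ and $\delta>0$. There exist $\eps\in(0,1)$ and a finite union $E$ of disjoint closed spherical caps such that the elasticity operator of \eqref{energy} has an exponent $\lambda$ in $\mathcal C_E$ which satisfies \eqref{close} with $h=\frac12$.
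\end{thm}

This is proved in Section~\ref{S5}. Both theorems are optimal, since the energy line itself is free of exponents. Together with Proposition~\ref{Psing} they show that Sobolev's inequality is all that one can say about the integrability of solutions.

\begin{cor}\label{C1}
Let $m\ge2$, $n>2m$, or let $m=1$, $n=3$. For every $p>\frac{2n}{n-2m}$ there are an operator and a cone as in Theorem~\ref{T1} or Theorem~\ref{T2}, respectively, and a real $f\in C_0^\infty(\Omega)$, $\Omega=\mathcal C_E\cap B_1$, such that the solution of \eqref{D} is not in $L^p$ in any neighbourhood of the vertex.
\end{cor}

By Sobolev's embedding, for any given $q>2$ and $s>0$ one may therefore arrange that $u$, extended by zero, belongs neither to $W^{m,q}$ nor to $H^{m+s}$. Since \eqref{Wiener} holds in all these examples, we obtain with Maz'ya's theorem for $n=2m$ the complete answer to the second question.

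\begin{cor}\label{C2}
Let $m\ge2$ and $n\ge2m$. Wiener's test is valid for all scalar operators \eqref{L} if and only if $n=2m$. For $n=2m+1$ there is an operator with positive fundamental solution for which the vertex of a cone satisfying \eqref{Wiener} is irregular. The test also fails for three-dimensional anisotropic elasticity.
\end{cor}

Here the positivity of $F$ is \cite[Corollary 1.4]{GRS}.

The main idea comes from \cite{GRS}. There, $F$ is written as an integral of $1/Q$ over spheres, following John \cite{Jo}. The symbol is then made to degenerate along a circular cone, so that this cone determines the sign of the integral. We apply this not to $F$ but to the potential of a homogeneous layer on the cone over $\Sigma$. In the limit its value on $\Sigma$ becomes, up to elementary factors, the square of a spherical function of hyperbolic space. This function has real zeros, and they lie exactly on the energy line. To reach all orders we integrate $1/Q$ over $\eta$, which is the Fourier dual of the method of descent in \cite{GRS}.

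\paragraph{Notation.}
We write $H^s=H^s(S;\C^\nu)$ and $H=H^m$. The sesquilinear $L^2(S)$-pairing, extended to $H^s\times H^{-s}$, is $\langle\cdot,\cdot\rangle$, and adjoints refer to it unless stated otherwise. The dot product on $\C^\nu$ is bilinear, and the Fourier transform is unitary. Functions in $H^m_0$ are extended by zero. Exponents are written as $\lambda=-h+z$.

\section{Basic observations}\label{S2}

In this section $L$ is any operator \eqref{L} with $n>2m$.

\subsection{The operator pencil in terms of the symbol}

We define $A(z)$ by
$$L\big(r^{m-n/2+z}\Phi\big)=r^{-m-n/2+z}A(z)\Phi .$$
It is a polynomial in $z$, and the coefficient of $z^j$ is a differential operator on $S$ of order at most $2m-j$. Hence $A(z):H^m\to H^{-m}$ is bounded and $A(z)-A(0)$ is compact.

For $|\re w|<\frac n2$ the Fourier transform of $r^{-n/2+w}\Phi$ is $r^{-n/2-w}\Lambda(w)\Phi$, where $\Lambda(w)$ multiplies spherical harmonics of degree $k$ by
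$$i^{-k}\,2^w\,\frac{\Gamma\big(\frac k2+\frac n4+\frac w2\big)}{\Gamma\big(\frac k2+\frac n4-\frac w2\big)};$$
see \cite[Chapter IV, \S4]{SW}. By continuity this holds for all distributions $\Phi$ on $S$. Stirling's formula shows that $\Lambda(w):H^s\to H^{s-\re w}$ is an isomorphism, with bounds locally uniform in $w$. Moreover $\Lambda(w)^{-1}=\Lambda(-\bar w)^*$.

\begin{lem}\label{Lfac}
For $|\re z|<h$ the operator $A(z):H^m\to H^{-m}$ is invertible, and
\begin{equation}\label{fac}
A(z)=\Lambda(m-\bar z)^*\,Q\,\Lambda(m+z),\qquad A(z)^{-1}=\Lambda(-m-\bar z)^*\,Q^{-1}\Lambda(z-m).
\end{equation}
\end{lem}

\begin{proof}
The identity defining $A(z)$ holds in all of $\R^n$. Indeed, both sides are homogeneous of a degree with real part greater than $-n$, so they cannot differ by a distribution supported at $0$. Its Fourier transform reads $Q\Lambda(m+z)=\Lambda(z-m)A(z)$.
\end{proof}

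In particular $A(i\tau)$ is Hermitian and coercive on $H$ for real $\tau$. Also $A(z)^*=A(-\bar z)$, first in the strip and then for all $z$. From now on $H$ carries the scalar product $\langle A(0)\Phi,\Psi\rangle$. We put
$$G:=A(0)^{-1},\qquad T(z):=GA(z)-I,$$
and denote by $\Pi_E$ the orthogonal projection of $H$ onto $H^m_0(S\setminus E)$. The operators $T(z)$ are compact, depend polynomially on $z$, and $T(0)=0$. We note that
\begin{equation}\label{orth}
\Pi_EG\mu=0\qquad\text{if }\mu\in H^{-m}\text{ is supported in }E .
\end{equation}

\begin{lem}\label{Lexp}
The number $-h+z$ is an exponent in $\mathcal C_E$ if and only if $I+\Pi_ET(z)$ is not invertible. In this case $\re z\neq0$, and $-h-\bar z$ is an exponent as well.
\end{lem}

\begin{proof}
The equation $\Phi+\Pi_ET(z)\Phi=0$ says that $\Phi\in H^m_0(S\setminus E)$ and $\langle A(z)\Phi,\Psi\rangle=0$ for all $\Psi$ in this space. This and the Fredholm alternative give the first claim. Coercivity excludes $\re z=0$. The compression of $I+T(z)$ to $H^m_0(S\setminus E)$ has index zero, and its adjoint in the scalar product of $H$ is the compression of $I+T(-\bar z)$. This gives the symmetry.
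\end{proof}

\subsection{Perturbing the cone}

The next statement is a variant of the Rouch\'e theorem of Gohberg and Sigal \cite{GS}. We give the proof because we only have weak convergence at our disposal.

\begin{prop}\label{Pstab}
Let $E_j\subset S$ be closed sets and $z_*\in\C$. Suppose that
$$\Pi_{E_j}T(z_*)\Phi\rightharpoonup-\Phi\qquad\text{weakly in }H$$
for some $\Phi\ne0$. Then for every $\delta>0$ and infinitely many $j$ there is an exponent $-h+z$ in $\mathcal C_{E_j}$ with $|z-z_*|<\delta$.
\end{prop}

\begin{proof}
After passing to a subsequence, $\Pi_j:=\Pi_{E_j}$ converges to some $M$ in the weak operator topology. Then $I+MT(z_*)$ annihilates $\Phi$. Since $I+MT(0)=I$, the analytic Fredholm theorem provides a circle $\mathcal K$ with centre $z_*$ and radius less than $\delta$ on which $I+MT(z)$ is invertible. We shall use that
\begin{equation}\label{weak}
\Psi_j\rightharpoonup\Psi,\ z_j\to z\quad\Longrightarrow\quad T(z_j)\Psi_j\to T(z)\Psi,\quad\Pi_jT(z_j)\Psi_j\rightharpoonup MT(z)\Psi .
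\end{equation}

We claim that $\|(I+\Pi_jT(z))^{-1}\|\le C$ for $z\in\mathcal K$ and large $j$. Otherwise we find, along a subsequence, unit vectors $\Psi_j\rightharpoonup\Psi$ and points $z_j\to z\in\mathcal K$ with $\Psi_j+\Pi_jT(z_j)\Psi_j\to0$. By \eqref{weak}, $\Psi+MT(z)\Psi=0$, so $\Psi=0$. But then $T(z_j)\Psi_j\to0$ and hence $\Psi_j\to0$, a contradiction.

Suppose now that for infinitely many $j$ the operator $I+\Pi_jT(z)$ is invertible everywhere inside $\mathcal K$. By the maximum principle the same bound holds at $z_*$. For any $g\in H$ the solutions of $\Psi_j+\Pi_jT(z_*)\Psi_j=g$ are then bounded, and by \eqref{weak} a weak limit solves $\Psi+MT(z_*)\Psi=g$. So $I+MT(z_*)$ is onto but not injective, which is impossible.
\end{proof}

\subsection{From exponents to singular solutions}

\begin{prop}\label{Psing}
Let $-h+z$ be an exponent in $\mathcal C_E$ with $\alpha:=\re z\in(0,h)$, and let $\Omega=\mathcal C_E\cap B_1$. Then there are a real $f\in C_0^\infty(\Omega)$ and $c>0$ such that the solution of \eqref{D} satisfies, for all small $t>0$,
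\begin{equation}\label{low}
\Big(t^{-n}\int_{t/2<|x|<4t}|u|^2\,dx\Big)^{1/2}\ge c\,t^{-h+\alpha}.
\end{equation}
In particular $u$ is not in $L^p$ near $0$ if $p(h-\alpha)\ge n$.
\end{prop}

\begin{proof}
By Lemma~\ref{Lexp} there is a nontrivial solution $U=r^{-h-\bar z}\Psi$ with $\Psi\in H^m_0(S\setminus E)$. Let $\chi\in C_0^\infty(B_{1/2})$ be equal to $1$ near $0$. The commutator $[L,\chi]U$ belongs to $H^{-m}(\R^n)$, so there is $v\in H^m_0(\Omega)$ with $Lv=[L,\chi]U$ in $\Omega$. Then $\zeta:=\chi U-v$ solves $L\zeta=0$ in $\Omega$. By Hardy's inequality $|x|^{k-m}\nabla^kv\in L^2$ for $0\le k\le m$, whereas $|x|^{-m}\chi U\notin L^2$. Hence $\zeta\ne0$, and we choose a real $f\in C_0^\infty(\Omega)$ with $\int f\cdot\zeta\ne0$.

Let $B$ be a symmetric bilinear Dirichlet form of $L$ with constant coefficients, containing only derivatives of order $m$. Let $\chi_t=\chi_1(\cdot/t)$ be smooth, equal to $0$ in $B_t$ and to $1$ outside $B_{2t}$. Both $\chi_t\zeta$ and $\chi_tu$ belong to $H^m_0(\Omega)$. So for small $t$
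$$\int f\cdot\zeta\,dx=B(u,\chi_t\zeta),\qquad0=B(\chi_tu,\zeta).$$
The integrands of the two forms agree outside $\{t<|x|<2t\}$. Therefore
$$\Big|\int f\cdot\zeta\,dx\Big|\le C\,[u]_t\,[\zeta]_t,\qquad\text{where }[g]_t^2:=\sum_{k=0}^m\int_{t<|x|<2t}|x|^{2k-2m}|\nabla^kg|^2\,dx .$$
Since $[U]_t=Ct^{-\alpha}$ and $[v]_t\le C$, we get $[u]_t\ge ct^\alpha$. On the other hand $Lu=0$ in $\Omega\cap B_{4t}$ for small $t$. The Caccioppoli inequality up to the boundary, which for $u\in H^m_0(\Omega)$ needs no smoothness of $\Omega$ (see e.g.\ \cite{Ba}), states that
$$[u]_t^2\le Ct^{-2m}\int_{t/2<|x|<4t}|u|^2\,dx .$$
This proves \eqref{low}. If $p(h-\alpha)\ge n$, H\"older's inequality shows that the integral of $|u|^p$ over these shells does not tend to $0$ with $t$.
\end{proof}

Since $n/h=\frac{2n}{n-2m}$, Corollary~\ref{C1} follows from Theorems~\ref{T1} and~\ref{T2} by taking $\delta$ small.

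\section{Developing the plane wave formula on a circular cone}\label{S3}

\subsection{Layers on $\boldsymbol\Sigma$}

The manifold $\Sigma$ from \eqref{Sigma} has codimension $n-d=2m-1$ in $S$. Let $\sigma$ be its normalised surface measure. By the trace theorem, functions in $H$ have traces in $H^{1/2}(\Sigma)$, and $b\sigma\in H^{-s}$ for all smooth $b$ and all $s>m-\frac12$. The codimension is too large for derivatives to have traces, and this has the following standard consequence.

\begin{lem}\label{Ltrace}
Let $E_j\subset S$ be closed sets with $\sup_{E_j}\operatorname{dist}(\cdot,\Sigma)\to0$. If $\Phi\in H$ has zero trace on $\Sigma$, then $\Pi_{E_j}\Phi\to\Phi$ in $H$.
\end{lem}

\begin{proof}
It suffices to approximate $\Phi$ by functions in $C_0^\infty(S\setminus\Sigma)$. By the Hahn--Banach theorem we must show that any $g\in H^{-m}$ supported in $\Sigma$ annihilates $\Phi$. We localise and flatten $\Sigma$. Then $\hat g$ is a polynomial in the normal frequency $\kappa\in\R^{2m-1}$, see \cite[Theorem 2.3.5]{Ho}. A nonconstant polynomial is not square integrable against $(1+|\kappa|^2)^{-m}d\kappa$. Hence $g=g_0\otimes\delta_0$, and integration over $\kappa$ shows that $g_0\in H^{-1/2}$. Thus $g$ acts on $H$ through the trace.
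\end{proof}

Let $b:\Sigma\to\R^\nu$ be smooth and even. For $|\re z|<\frac12$ we set
$$\hat b_z:=\Lambda(z-m)(b\sigma),$$
and extend $\hat b_z$ to $\R^n\setminus\{0\}$ as a homogeneous function of degree $-h-z$. This is justified by the first part of the next lemma.

\begin{lem}\label{Llayer}
Let $b,b'$ be as above and $|\re z|<\frac12$.
\begin{enumerate}
\item[(i)] $\hat b_z$ is even, does not depend on $\eta$, and is bounded in $L^2(S)$ locally uniformly in $z$.
\item[(ii)] On the open set $\{|\xi_0|\cos\beta>|\xi'|\sin\beta\}$ one has
\begin{equation}\label{cos}
\hat b_z(\xi)=(2\pi)^{-n/2}\,\Gamma(h+z)\cos\frac{\pi(h+z)}2\int_\Sigma|(\xi,0)\cdot\omega|^{-h-z}\,b(\omega)\,d\sigma(\omega).
\end{equation}
\item[(iii)] For any symbol $Q$,
\begin{equation}\label{pw}
\big\langle A(z)^{-1}(b\sigma),b'\sigma\big\rangle=\int_SQ(\theta)^{-1}\hat b_z(\theta)\cdot\hat b'_{-z}(\theta)\,d\theta .
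\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
We have $\hat b_z\in H^{m-s-\re z}$ for all $s>m-\frac12$, which gives the $L^2$-bound. The extension of $\hat b_z$ is the Fourier transform of the even measure $r^{h+z-1}dr\,b\,d\sigma$. This measure lives on $\{y=0\}$, so (i) follows.

Inserting a factor $\exp(-tr)$, the Fourier transform becomes
$$(2\pi)^{-n/2}\,\Gamma(h+z)\int_\Sigma\big(t+i(\xi,0)\cdot\omega\big)^{-h-z}b\,d\sigma .$$
On the set in (ii), $(\xi,0)\cdot\omega$ does not vanish for $\omega\in\Sigma$. So we may let $t\downarrow0$ locally uniformly, and the evenness of $b\sigma$ yields \eqref{cos}.

Finally, \eqref{pw} follows from \eqref{fac}, because the complex conjugate of $\hat b'_{-\bar z}$ is $\hat b'_{-z}$ for real even $b'$.
\end{proof}

\subsection{Zeros on the energy line}

Since $\beta<\frac\pi4$, formula \eqref{cos} holds in a neighbourhood of
$$Z:=\{\xi\in\mathbb S^d:\ |\xi_0|=|\xi'|\}.$$
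For the scalar density $b=1$, the function $\hat 1_z$ takes by symmetry a constant value $\psi(z)$ on $Z$. Define $\rho\in(0,\infty)$ by $\tanh\rho=\tan\beta$. Then
\begin{equation}\label{psi}
\psi(z)=(2\pi)^{-n/2}\,\Gamma(h+z)\cos\frac{\pi(h+z)}2\,\Big(\frac2{\cos2\beta}\Big)^{(h+z)/2}\varphi_z(\rho),
\end{equation}
where $\varphi_z(\rho)$ is the mean value of $(\cosh\rho+t_1\sinh\rho)^{-h-z}$ over $t\in\mathbb S^{d-1}$. Because $h=\frac{d-1}2$, this is the classical spherical function of $d$-dimensional hyperbolic space, see \cite{He}.

\begin{lem}\label{Lzero}
For every real $\tau\ne0$ there is $\beta\in(0,\frac\pi4)$ such that $\psi(i\tau)=0$. The holomorphic function $\psi(z)\psi(-z)$ does not vanish identically.
\end{lem}

\begin{proof}
The mean value of $(x_0+x'\cdot t)^{-h-z}$ over $t\in\mathbb S^{d-1}$ solves the wave equation in $\{x_0>|x'|\}$. In the coordinates $x_0=R\cosh\rho$, $|x'|=R\sinh\rho$ it equals $R^{-h-z}\varphi_z(\rho)$, and the wave equation reads
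$$\varphi_z''+2h\coth\rho\ \varphi_z'=(z^2-h^2)\varphi_z .$$
For $z=i\tau$ the coefficients are real. The Wronskian $(\sinh\rho)^{2h}(\varphi_z'\bar\varphi_z-\varphi_z\bar\varphi_z')$ is constant and vanishes at $\rho=0$. As $\varphi_z(0)=1$, it follows that $\varphi_{i\tau}$ is real. The function $g=(\sinh\rho)^h\varphi_{i\tau}$ satisfies
$$g''+\Big(\tau^2-\frac{h(h-1)}{\sinh^2\rho}\Big)g=0,$$
so it has a zero $\rho>0$ by Sturm's comparison theorem. For the last claim, observe that $\varphi_z>0$ for real $z$.
\end{proof}

We shall pass to the limit in \eqref{pw} by means of the following elementary fact.

\begin{remark}\label{Rconc}
Let $Z'$ be $Z$ or one of its two components. Let $k_\eps\ge0$ be functions on $\mathbb S^d$ whose integrals tend to $k$, and which tend to $0$ uniformly outside each neighbourhood of $Z'$. Suppose that $Y_z$ is bounded in $L^1(\mathbb S^d)$ locally uniformly in $z$, is jointly continuous in $(z,\xi)$ for $\xi$ near $Z'$, and has a constant value $Y(z)$ on $Z'$. Then $\int k_\eps Y_z\to kY(z)$ locally uniformly in $z$.
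\end{remark}

\section{Exponents near the energy line for $\boldsymbol{m\ge2}$}\label{S4}

We consider the symbol \eqref{Qeps}, which is elliptic for $\eps>0$. For $m=2$ and $\eps=0$ its restriction to $\eta=0$ is the limiting symbol of \cite[Section 5]{GRS}. With $A_\eps$ the corresponding pencil, we define the holomorphic function
$$W_\eps(z):=\big\langle A_\eps(z)^{-1}\sigma,\sigma\big\rangle,\qquad|\re z|<\tfrac12 .$$

\begin{prop}\label{PW}
There are constants $c_\eps>0$ such that $W_\eps(z)/c_\eps\to\psi(z)\psi(-z)$ locally uniformly as $\eps\downarrow0$.
\end{prop}

\begin{proof}
\textbf{Step 1. Descent to $\R^{d+1}$.} Let $J(\xi,\eta)$ be homogeneous of degree $-n$ and integrable on $S$. Computing the integral of $J$ over $\{0<\log|\xi|<1\}$ in two ways gives
$$\int_SJ\,d\theta=\int_{\mathbb S^d}\int_{\R^{2m-2}}J(\xi,\eta)\,d\eta\,d\xi .$$
The function $Y_z:=\hat1_z\hat1_{-z}$ is homogeneous of degree $2m-n$ and depends only on $\xi$. Hence \eqref{pw} becomes
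\begin{equation}\label{desc}
W_\eps(z)=\int_{\mathbb S^d}q_\eps(\xi)Y_z(\xi)\,d\xi,\qquad q_\eps(\xi):=\int_{\R^{2m-2}}\frac{d\eta}{Q_\eps(\xi,\eta)} .
\end{equation}
The same identity for $|Y_z|/Q_1$, together with Lemma~\ref{Llayer}(i), shows that $Y_z$ is bounded in $L^1(\mathbb S^d)$ locally uniformly in $z$.

\textbf{Step 2. Concentration on $Z$.} For $|\xi|=1$ put
$$a:=\big((\xi_0^2-|\xi'|^2)^2+\eps^2\big)^{1/2}\ge\eps .$$
The substitution $|\eta|^2=as$ yields
$$q_\eps(\xi)=\frac{|\mathbb S^{2m-3}|}{2a}\int_0^\infty\Big(\frac s{s+\eps^2/a}\Big)^{m-2}\frac{ds}{1+s^2}.$$
As $\eps^2/a\le\eps$, the last integral tends to $\frac\pi2$ uniformly in $\xi$. So $q_\eps$ stays bounded outside each neighbourhood of $Z$. Since $\xi_0^2-|\xi'|^2$ vanishes to first order on $Z$, its reciprocal is not integrable, and $c_\eps:=\int_{\mathbb S^d}q_\eps\to\infty$. Now Remark~\ref{Rconc} applies to $k_\eps=q_\eps/c_\eps$.
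\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
We may assume that $\tau\ne0$, and we take $\beta$ from Lemma~\ref{Lzero}. By Proposition~\ref{PW} and Hurwitz's theorem, for small $\eps$ the function $W_\eps$ has a zero $z_*$ with $|z_*-i\tau|<\delta/2$. We fix such an $\eps$ and put
$$\Phi:=A_\eps(z_*)^{-1}\sigma\in H\setminus\{0\}.$$
Both $Q_\eps$ and $\sigma$ are invariant under orthogonal maps of $x'$ and under $x\mapsto-x$. These maps act transitively on $\Sigma$. So the trace of $\Phi$ is constant, and it equals $W_\eps(z_*)=0$.

Let $E_j:=\{\omega\in S:\operatorname{dist}(\omega,\Sigma)\le1/j\}$. For large $j$ the set $S\setminus E_j$ is smooth, and it is connected because $\Sigma$ has codimension at least $3$. We have $T(z_*)\Phi=G\sigma-\Phi$. Hence \eqref{orth} and Lemma~\ref{Ltrace} give
$$\Pi_{E_j}T(z_*)\Phi=-\Pi_{E_j}\Phi\to-\Phi .$$
By Proposition~\ref{Pstab}, for some large $j$ there is an exponent $-h+z$ in $\mathcal C_{E_j}$ with $|z-i\tau|<\delta$. By Lemma~\ref{Lexp} we have $\re z\ne0$, and we may replace $z$ by $-\bar z$ to achieve $\re z>0$. This does not change $|z-i\tau|$.
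\end{proof}

\section{Further examples: anisotropic elasticity for $\boldsymbol{n=3}$}\label{S5}

Now $m=1$, $d=2$, $h=\frac12$, and $\Sigma$ consists of two circles. Removing a neighbourhood of $\Sigma$ would split space into graph cones, for which \eqref{strip} holds. Instead we remove many tiny caps centred on $\Sigma$. For our material they turn out to constrain the axial displacement much more strongly than the radial one. The axial displacement then plays the role of the scalar function in Section~\ref{S4}.

\subsection{The symbol and the fundamental matrix}

The symbol of \eqref{energy} is given by
$$Q_\eps(\xi)v\cdot v=(\xi\cdot v)^2+|\xi_0v'+v_0\xi'|^2+\eps^2|\xi|^2|v|^2 .$$
Let $e_0,e_1,e_2$ be the standard basis. We write $\theta\in S$ as $\theta=e_0\cos\vartheta+e\sin\vartheta$ with $\vartheta\in[0,\pi]$ and a unit vector $e\perp e_0$. Let $e^\perp$ be a unit vector orthogonal to $e_0$ and $e$, and put $v_\pm:=(e_0\pm e)/\sqrt2$. These three vectors are eigenvectors of $Q_\eps(\theta)$, and
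\begin{equation}\label{Qinv}
Q_\eps(\theta)^{-1}=\sum_\pm\frac{v_\pm\otimes v_\pm}{(\cos\vartheta\pm\sin\vartheta)^2+\eps^2}+\frac{e^\perp\otimes e^\perp}{\cos^2\vartheta+\eps^2}.
\end{equation}
The fundamental matrix is even, smooth away from $0$ and homogeneous of degree $-1$. On $S$ it is given by the classical formula \cite{Sy}
\begin{equation}\label{F}
F_\eps(\omega)=\frac1{8\pi^2}\int_{S\cap\omega^\perp}Q_\eps(\theta)^{-1}\,d\mathcal H^1(\theta),
\end{equation}
which is the matrix analogue of \cite[Theorem 1.2]{GRS} for $n=2m+1$.

We call a vector field \emph{symmetric} if it is even and satisfies $b(Ox)=Ob(x)$ for all orthogonal maps $O$ fixing $e_0$. A symmetric field on $S$ has no component along $e^\perp$. The symmetric fields on $\Sigma$ are smooth and form a two-dimensional space $\mathcal B$. It has the real, pointwise orthonormal basis $b^0,b^1$ determined by
$$b^k(p)=e_k,\qquad p:=e_0\cos\beta+e_1\sin\beta .$$
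Notice that $b^0\equiv e_0$. By the invariance of $Q_\eps$, the formulae
$$(\mathcal F_\eps b)(\omega):=F_\eps(\omega)b(\omega),\qquad\mathcal W_\eps(z)b:=\big(A_\eps(z)^{-1}(b\sigma)\big)\big|_\Sigma$$
define linear maps of $\mathcal B$ into itself.

\begin{prop}\label{Pdet}
As $\eps\downarrow0$ one has, locally uniformly in $|\re z|<\frac12$,
$$\eps^2\det\big(\mathcal F_\eps+\mathcal W_\eps(z)\big)\to\frac\pi{4\sin\beta}\,\psi(z)\psi(-z).$$
\end{prop}

\begin{proof}
\textbf{Step 1. The matrix $\mathcal F_\eps$.} Its entries are $F_\eps(p)e_k\cdot e_j$ for $j,k\in\{0,1\}$. The circle $S\cap p^\perp$ is parametrised by
$$\theta(t)=e_2\cos t+(e_1\cos\beta-e_0\sin\beta)\sin t .$$
On it $|\cos\vartheta\pm\sin\vartheta|\ge\cos\beta-\sin\beta>0$, so the first two terms of \eqref{Qinv} stay bounded. In the third term $\cos\vartheta=-\sin\beta\sin t$. This vanishes at $t=0$ and $t=\pi$, where $e^\perp=\pm e_1$. Moreover
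$$\int_0^{2\pi}\frac{\eps\,dt}{\sin^2\beta\sin^2t+\eps^2}\to\frac{2\pi}{\sin\beta}.$$
Hence \eqref{F} yields
$$\eps\mathcal F_\eps\to\begin{pmatrix}0&0\\0&c_1\end{pmatrix},\qquad c_1:=\frac1{4\pi\sin\beta}.$$

\textbf{Step 2. The matrix $\mathcal W_\eps$.} The fields $\hat b^k_z$ are symmetric, so the third term of \eqref{Qinv} does not contribute to \eqref{pw}. The other two contribute equally, since $v_+(-\theta)=v_-(\theta)$. Thus
$$\eps\,\mathcal W_\eps(z)_{jk}=2\int_S\frac{\eps\,(\hat b^k_z\cdot v_-)(\hat b^j_{-z}\cdot v_-)}{(\cos\vartheta-\sin\vartheta)^2+\eps^2}\,d\theta .$$
The kernel $\eps/((\cos\vartheta-\sin\vartheta)^2+\eps^2)$ concentrates on the component $\{\vartheta=\frac\pi4\}$ of $Z$, and its integral tends to $\pi^2$. On this circle $\hat b^k_z\cdot v_-$ has a constant value $\ell_k(z)$, and $\ell_0=\psi/\sqrt2$. By Lemma~\ref{Llayer} and Remark~\ref{Rconc},
$$\eps\,\mathcal W_\eps(z)_{jk}\to2\pi^2\ell_k(z)\ell_j(-z).$$
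This limit has rank at most one. So the determinant of the sum of the two limits is $2\pi^2c_1\ell_0(z)\ell_0(-z)$, as claimed.
\end{proof}

\subsection{Many thin cones}

In this subsection $\eps$ is fixed and omitted. For $N\in\mathbb N$ let $p_1,\dots,p_{2N}\in\Sigma$ be the points
$$\pm\Big(\cos\beta,\ \sin\beta\cos\frac{2\pi k}N,\ \sin\beta\sin\frac{2\pi k}N\Big),\qquad k=1,\dots,N.$$
With $\varrho:=\exp(-N)$ we put
$$D_i:=\{\omega\in S:|\omega-p_i|\le\varrho\},\qquad E_N:=\bigcup_{i=1}^{2N}D_i .$$
For large $N$ these caps are disjoint. The next result is of the ``strange term'' type of Cioranescu and Murat \cite{CM}, and its proof follows their method of correctors.

\begin{prop}\label{Phom}
Let $b\in\mathcal B$, and let $g\in H$ have the trace $\mathcal Fb+\mathcal W(0)b$ on $\Sigma$. Then
$$\Pi_{E_N}g\rightharpoonup g-G(b\sigma)\qquad\text{weakly in }H.$$
\end{prop}

\begin{proof}
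The prescribed trace is smooth. So $g$ is the sum of a smooth field and a field with zero trace, and by Lemma~\ref{Ltrace} we may assume that $g$ is smooth.

\textbf{Step 1. The kernel of $G$.} For a finite measure $\mu\in H^{-1}$, the convolution $F*(r^{-5/2}\mu)$ is homogeneous of degree $-\frac12$, and $L$ maps it to $r^{-5/2}\mu$. By \eqref{fac}, $A(0)$ is injective on distributions. Hence $G\mu$ is obtained by integrating $\mu$ against
$$G(\omega,\omega')=\int_0^\infty F(\omega-r\omega')\,r^{-1/2}\,dr .$$
This kernel is continuous off the diagonal. With $t:=|\omega-\omega'|$ we claim that
\begin{equation}\label{Gasy}
G(\omega,\omega')=2F(\omega)\log\frac1t+O(1),\qquad|\nabla_\omega G(\omega,\omega')|\le\frac Ct .
\end{equation}
It is enough to consider $t<\frac14$. We have $|\omega-r\omega'|^2=(1-r)^2+rt^2$. This gives the gradient bound, and it shows that the ranges $|1-r|\le2t$ and $|1-r|\ge\frac12$ contribute $O(1)$ to $G$. In the remaining range we write $\omega-r\omega'=(1-r)\omega+r(\omega-\omega')$. As $F$ is even and homogeneous,
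$$F(\omega-r\omega')\,r^{-1/2}=\frac{F(\omega)}{|1-r|}+O\Big(1+\frac t{(1-r)^2}\Big),$$
and integration proves \eqref{Gasy}.

\textbf{Step 2. Discrete potentials.} Let $\mu_i$ be the uniform probability measure on $D_i$ and
$$V_N:=G\Big(\frac1{2N}\sum_ib(p_i)\mu_i\Big),\qquad V:=G(b\sigma).$$
By \eqref{Gasy}, $V$ is continuous, and $V|_\Sigma=\mathcal W(0)b$. Let $|\omega-p_i|\le2\varrho$. Since
$$\int\log\frac1{|\omega-\omega'|}\,d\mu_i(\omega')=N+O(1),$$
the $i$-th term of $V_N(\omega)$ equals $F(p_i)b(p_i)+O(1/N)$. Its gradient is $O(1/(N\varrho))$.

The other terms form a Riemann sum for $V(p_i)$. Those with $|p_k-p_i|\le s$ contribute $O(s\log\frac1s)$ uniformly in $N$, and on the rest of $\Sigma$ the kernel is uniformly continuous. So their sum is $V(p_i)+o(1)$, uniformly in $i$ and $\omega$. Its gradient is $O(\log N)$.

By the assumption on the trace of $g$, the vectors $a_i:=(g-V_N)(p_i)$ therefore satisfy $\max_i|a_i|\to0$, and
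\begin{equation}\label{osc}
|g-V_N-a_i|+\varrho\,|\nabla(g-V_N)|\le\frac CN\qquad\text{for }|\omega-p_i|\le2\varrho .
\end{equation}
In particular $V_N$ is uniformly bounded on $E_N$. Hence
$$\|V_N\|_H^2=\frac1{2N}\sum_i\int b(p_i)\cdot\overline{V_N}\,d\mu_i\le C .$$
The measures defining $V_N$ converge weakly to $b\sigma$, and so $V_N\rightharpoonup V$ in $H$.

\textbf{Step 3. Correction on the caps.} We choose two cut-off functions $\chi_i$ and $\tilde\chi_i$, both equal to $1$ for $|\omega-p_i|\le\frac32\varrho$. The first vanishes for $|\omega-p_i|\ge2\varrho$ and satisfies $|\nabla\chi_i|\le C/\varrho$. The second is the logarithmic cut-off which vanishes for $|\omega-p_i|\ge\sqrt\varrho$, so that $\|\tilde\chi_i\|_{H^1}^2\le C/N$. For large $N$ the supports belonging to different $i$ are disjoint. By \eqref{osc}, the field
$$R_N:=\sum_{i=1}^{2N}\big(\tilde\chi_i\,a_i+\chi_i\,(g-V_N-a_i)\big)$$
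satisfies
$$\|R_N\|_H^2\le C\max_i|a_i|^2+\frac CN\to0 .$$
Now $g-V_N-R_N$ vanishes near $E_N$, while $\Pi_{E_N}V_N=0$ by \eqref{orth}. We conclude that
$$\Pi_{E_N}g=g-V_N-R_N+\Pi_{E_N}R_N\rightharpoonup g-V .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Again we may assume that $\tau\ne0$, and we take $\beta$ from Lemma~\ref{Lzero}. By Proposition~\ref{Pdet} and Hurwitz's theorem, for small $\eps$ there are $z_*$ with $|z_*-i\tau|<\delta/2$ and $b\in\mathcal B\setminus\{0\}$ such that
$$\mathcal Fb+\mathcal W(z_*)b=0 .$$
Then $\Phi:=-A(z_*)^{-1}(b\sigma)$ is not zero and has the trace $\mathcal Fb$. Therefore
$$g:=-T(z_*)\Phi=\Phi+G(b\sigma)$$
satisfies the assumption of Proposition~\ref{Phom}, and we obtain $\Pi_{E_N}T(z_*)\Phi\rightharpoonup-\Phi$. As in the proof of Theorem~\ref{T1}, Proposition~\ref{Pstab} and Lemma~\ref{Lexp} give an exponent satisfying \eqref{close} in $\mathcal C_{E_N}$ for some large $N$.
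\end{proof}

\begin{remark}
The cones may also be chosen polyhedral. In Section~\ref{S4} any closed neighbourhoods shrinking to $\Sigma$ will do. In Proposition~\ref{Phom} each $D_i$ may be replaced by any closed set which contains it and lies in $\{|\omega-p_i|<\frac32\varrho\}$, for instance a circumscribed regular hexagon.
\end{remark}

\begin{remark}
Our proofs give no explicit values of $\eps$, nor of the size of $E$. It would be interesting to know how much anisotropy is needed before unbounded solutions appear at a conical point in dimension $n=2m+1$.
\end{remark}

\end{document}
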